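# The exact order of the error term for counting matrices in SLₙ(ℤ)

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge5$, the number of matrices in $\mathrm{SL}_n(\mathbb Z)$ of Frobenius norm at most $T$ is $c_nT^{n^2-n}+O(T^{n^2-n-2})$, and this error term is best possible. We determine the error asymptotically and count the matrices on each individual sphere. For large $n$ we prove the same bound for every Euclidean norm, and the optimal bound $O(T^{n^2-n-p})$ for $\ell^p$ norms with $p$ even.

## 1. Introduction

Let $G=\mathrm{SL}_n(\mathbb R)$, $\Gamma=\mathrm{SL}_n(\mathbb Z)$, $\|g\|^2=\operatorname{tr}(g^tg)$, and
$$d=n(n-1),\qquad k=d/2,\qquad D=n(n+1)/2 .$$
For $z,w\in G$ write
$$\#\{\gamma\in\Gamma:\|z^{-1}\gamma w\|\le T\}=c_nT^d+E_n(T;z,w),\qquad c_n=\frac{\pi^{n^2/2}}{k!\,\Gamma(n/2)\,\zeta(2)\cdots\zeta(n)} .$$
Gorodnik and Nevo [GN, Example 4.3] call the case $z=w=I$ the most basic example of the non-Euclidean lattice point counting problem.

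### Previous results

The bound $E_n\ll T^{d-\delta_n+\varepsilon}$ is known with the following exponents.

- Duke, Rudnick and Sarnak [DRS] proved $\delta_n=1/(n+1)$. The ergodic method of [GN] recovers this, and Gorodnik, Nevo and Yehoshua [GNY] roughly doubled it for large $n$.
- The record for given $z,w$ is due to Blomer and Lutsko [BL]: $\delta_3=1$, $\delta_4=6/5$ and $\delta_n=1+1/\sqrt2+O(1/n)$. They identify $2(n-1)/(n+1)$, the analogue of Selberg's exponent for $n=2$, as the limit of the spectral method.
- Chatzakos, Dimakis and Katsivelos [CDK] obtained $\delta_n=\min(n/2,2)$ for *almost all* $(z,w)$. Their method applies to no prescribed pair. They also showed that $E_n(T;I,I)=\Omega(T^{d-2})$.

For general norms on $M_n(\mathbb R)$, [GN2, Corollary 2.3] gives a saving with exponent of order $1/n$.

### New results

**Theorem 1.** *Let $n\ge5$, let $P,Q$ be positive definite symmetric integer matrices, and put $F(g)=\operatorname{tr}(g^tPgQ)$ and $c=c_n(\det PQ)^{-(n-1)/2}$. There are $\eta>0$ and a bounded function $\mathfrak B:\mathbb Z\to\mathbb R$, given by (5.3), such that*
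$$\#\{\gamma\in\Gamma:F(\gamma)\le T^2\}=cT^d+ck\big(\mathfrak B(\lfloor T^2\rfloor)-\{T^2\}\big)T^{d-2}+O(T^{d-2-\eta}).$$
*Here $\{\cdot\}$ is the fractional part. In particular, $E_n(T;I,I)$ is $O(T^{d-2})$ and is not $o(T^{d-2})$.*

The classical Euclidean sphere problem is solved in the same range $n\geq5$.

**Corollary 2.** *Let $n\ge5$. There is $\eta>0$ such that for positive integers $m$,*
$$\#\{\gamma\in\Gamma:\|\gamma\|^2=m\}=c_nk\,\mathfrak S(m)\,m^{k-1}+O(m^{k-1-\eta}),$$
*where the product of local densities $\mathfrak S(m)$ satisfies $\mathfrak S(m)\asymp1$. The number of $\gamma\in\Gamma$ with $\|\gamma\|\le T$ and $\|\gamma\|^2$ prime is asymptotic to a positive constant times $T^d/\log T$.*

The last assertion is the higher rank version of the hyperbolic prime number problem of [FI]. For large $n$ we need neither rationality nor symmetry of the norm.

**Theorem 3.** *For each even $p\ge2$ there is $n_0(p)$ with the following property. Let $n\ge n_0(p)$, let $L_1,\dots,L_{n^2}$ be linearly independent real linear forms on $M_n(\mathbb R)$, and put $F=\sum_l L_l^p$. Then, for some $c_F>0$,*
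$$\#\{\gamma\in\Gamma:F(\gamma)\le T^p\}=c_FT^d+O(T^{d-p}).$$

The case $p=2$ covers every Euclidean norm. It gives $E_n(T;z,w)\ll T^{d-2}$ for **all** $z,w$. If $F$ has integer coefficients, the count is constant for $m\le T^p<m+1$, so the error term is best possible.

Our $n_0(p)$ is effective but very large. We obtain nothing new for $n\le4$.

### Method

We use the circle method on $\Gamma$. A sum over a norm ball is written as an average over $\Gamma\backslash G$ of bilinear sums over products $\gamma_1\gamma_2$. Bilinear sums on groups were used in the circle method by Bourgain and Kontorovich [BK]. Here the key point is that the condition $\det=1$ costs a power of order $n$, whereas the cancellation gains a power of order $n^2$. Spectral theory is needed only on the major arcs.

**Conventions.** We write $e(x)=e^{2\pi ix}$ and normalise $\operatorname{vol}(\Gamma\backslash G)=1$. Implied constants may depend on $n,F,\varepsilon$, and $T$ is large.

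Call a real phase *negligible* if it is a sum of $O(1)$ products of bounded functions of separate variables. By Taylor expansion, its exponential is a linear combination of products of $1$-bounded functions of those variables, with coefficients of total mass $O(1)$. It may therefore be dropped from a multilinear sum with arbitrary bounded coefficients.

For real $u_1,\dots,u_m$ with sum zero we have $\sum_j|u_i-u_j|\ge m|u_i|$, and hence
$$\sum_{i<j}|u_i-u_j|\ge\frac m2\sum_i|u_i|.\tag{1.1}$$

## 2. Factorising sums over Γ

If $g$ has columns $v_1,\dots,v_n$, put $H_j(g)=|v_1\wedge\dots\wedge v_j|$.

**Lemma 4.** *Let $0<R_1\le\dots\le R_n$, and let $\mathcal A$ be the set of $\gamma\in\Gamma$ with $|v_j|\le R_j$ for all $j$. For $\gamma\in\mathcal A$ put $\delta(\gamma)=H_{n-1}(\gamma)/(R_1\cdots R_{n-1})\le1$.*

*(a) For $0<\delta\le1$, the number of $\gamma\in\mathcal A$ with $\delta(\gamma)\le\delta$ is $\ll\delta\,(R_1\cdots R_n)^{n-1}$.*

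*(b) The number of elements of $\mathcal A$ with the same first $n-1$ columns as $\gamma$ is $\ll R_n^{n-1}/H_{n-1}(\gamma)$.*

*Proof.* Let $N$ be the upper unitriangular group. Within a coset $\gamma N(\mathbb Z)$, $\gamma\in\mathcal A$, the $j$-th column runs over a translate of the lattice spanned by $v_1,\dots,v_{j-1}$. This lattice has a fundamental cell of volume $H_{j-1}$ and diameter $\ll R_j$. So there are $\ll R_j^{j-1}/H_{j-1}$ choices for that column. This proves (b).

The number of cosets with $H_j\asymp h_j$ for all $j<n$ is $\ll\prod h_j^2$. Indeed, for a small neighbourhood $\mathcal O$ of the identity, the sets $\mathcal O\gamma$ embed disjointly in the region of $G/N(\mathbb Z)$ where $H_j\asymp h_j$. In Iwasawa coordinates, Haar measure has density proportional to $\prod_{j<n}H_j^2\,dH_j/H_j$ on the diagonal part. So this region has volume $\ll\prod h_j^2$.

These cosets therefore contain $\ll\prod_{j\le n}R_j^{j-1}\prod_{j<n}h_j$ elements of $\mathcal A$. Summing over dyadic $h_j\le R_1\cdots R_j$, with $h_{n-1}\le\delta R_1\cdots R_{n-1}$, gives (a). ∎

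Let $\lambda$ run over the positive vectors with $\lambda_1\cdots\lambda_n=1$ and $\lambda_{j+1}/\lambda_j\in\{1,2,4,\dots\}$. Put
$$\omega(\lambda)=\prod_{i<j}\lambda_i/\lambda_j,\qquad\text{so that}\qquad\sum_\lambda\omega(\lambda)^{1/2}<\infty .$$
Write $T=XY$ with $1\le Y\le X$, and let $C$ be a large constant. Define two subsets of $\Gamma$:

- $\mathcal A_\lambda$ consists of the matrices whose $j$-th column has length at most $CX\lambda_j$ for every $j$;
- $\mathcal B_\lambda$ consists of the matrices whose $j$-th row has length at most $CY/\lambda_j$ for every $j$.

Transposing and reversing the order of the indices turns $\mathcal B_\lambda$ into a set of the first kind, with $Y$ in place of $X$ and the same value of $\omega$. Lemma 4 gives $|\mathcal A_\lambda|\ll X^d$ and $|\mathcal B_\lambda|\ll Y^d$. For $\mathcal A_\lambda$, the bound in Lemma 4(b) equals $\lambda_n^n/\delta(\gamma)$.

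For $\Phi:\Gamma\to\mathbb C$ put
$$\mathcal M_\lambda(\Phi)=\max_{|f_1|,|f_2|\le1}\Big|\sum_{\gamma_1\in\mathcal A_\lambda}\sum_{\gamma_2\in\mathcal B_\lambda}f_1(\gamma_1)f_2(\gamma_2)\Phi(\gamma_1\gamma_2)\Big| .$$

**Lemma 5.** *Let $|\Phi|\le1$, and let $\varphi$ be a smooth function on $M_n(\mathbb R)$ supported in a fixed ball. Then, for some $r=r(n)$,*
$$\sum_{\gamma\in\Gamma}\varphi(\gamma/T)\Phi(\gamma)\ll\|\varphi\|_{C^r}\Big(T^{d-n/2}+\sum_\lambda\omega(\lambda)\mathcal M_\lambda(\Phi)\Big).$$

*Proof.* Put $\nu(g)=g^{-1}e_n/|g^{-1}e_n|$, so that $|g\nu(g)|=1/H_{n-1}(g^t)$. Fix a smooth $\psi\ge0$ supported in $[1/2,2]$ with $\psi(1)>0$, and set
$$W(g,g_2)=\mathbf 1_{\|g_2\|\le nY}\ \psi\big(Y^{1-n}/|g_2\nu(g)|\big).$$
By rotation invariance, $c_Y=\int_GW(g,g_2)\,dg_2$ does not depend on $g$.

Choose $\varrho\in\mathrm{SO}(n)$ with $\varrho\nu(g)=e_n$. Write $g_2=ua_Y\varrho$, where $a_Y=\operatorname{diag}(Y,\dots,Y,Y^{1-n})$. We have $W\gg1$ for $u$ in a fixed neighbourhood of the identity, so $c_Y\gg1$.

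If $W\ne0$, all columns of $u$ are bounded, and hence so is $u^{-1}$. For $\|g\|\ll T$, the matrix $g_1=gg_2^{-1}=g\varrho^{-1}a_Y^{-1}u^{-1}$ then satisfies
$$\|g_1\|\ll X+Y^{n-1}/H_{n-1}(g^t).$$
Thus $\|g_1\|\le C_1X$ for a constant $C_1$, unless $H_{n-1}(g^t)<T^{n-1}X^{-n}$. By Lemma 4(a), there are $\ll T^dX^{-n}\le T^{d-n/2}$ such exceptional $g\in\Gamma$. Up to an admissible error, our sum is therefore
$$c_Y^{-1}\sum_\gamma\varphi(\gamma/T)\Phi(\gamma)\int_G\mathbf 1_{\|\gamma g_2^{-1}\|\le C_1X}\,W(\gamma,g_2)\,dg_2 .$$

Let $\mathcal F$ be a fundamental domain for $\Gamma\backslash G$. Substitute $g_2=x^{-1}\gamma_2$, $\gamma=\gamma_1\gamma_2$ and $g_1=\gamma_1x$, with $x\in\mathcal F$. Since $|g_2\nu(g_1g_2)|^{-1}=|g_2^{-1}\nu(g_1)|$, we obtain
$$c_Y^{-1}\int_{\mathcal F}\sum_{\substack{\|g_1\|\le C_1X\\ \|g_2\|\le nY}}\Phi(\gamma_1\gamma_2)\ \varphi\Big(\frac{g_1}X\frac{g_2}Y\Big)\,\psi\big(|\operatorname{adj}(g_2/Y)\,\nu(g_1)|\big)\,dx .$$
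The product of the last two factors is a fixed smooth function of the bounded variables $(g_1/X,\nu(g_1))$ and $g_2/Y$. After inserting a cutoff, Fourier inversion separates these variables at cost $O(\|\varphi\|_{C^r})$.

Finally, take $\mathcal F$ inside a Siegel set. It then splits into pieces $\mathcal F_\lambda$ of volume $\ll\omega(\lambda)$, with $\operatorname{diag}(\lambda)\mathcal F_\lambda$ contained in a fixed compact set. For $x\in\mathcal F_\lambda$, the conditions on $g_1,g_2$ force $\gamma_1\in\mathcal A_\lambda$ and $\gamma_2\in\mathcal B_\lambda$. ∎

## 3. A Weyl inequality on Γ

In Sections 3–5 we assume $n\ge5$, take $F$ as in Theorem 1, and put
$$\Theta(\tau)=\sum_{\gamma\in\Gamma}e^{-\tau F(\gamma)},\qquad\tau=T^{-2}-2\pi i\alpha .$$
Let $A(\gamma)$ be the upper left $(n-1)\times(n-1)$ block of $\gamma^tP\gamma$.

**Lemma 6.** *Given $A(\gamma)=A$, there are $\ll(\det A)^\varepsilon$ possibilities for the first $n-1$ columns of $\gamma\in\Gamma$.*

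*Proof.* Write $S=\gamma^tP\gamma=\begin{pmatrix}A&b\\b^t&s\end{pmatrix}$, $\Delta=\det P$ and $h=\det A$. Then $s-b^tA^{-1}b=\Delta/h$. So $(A,b)$ determines $S$, and $S$ determines $\gamma$ up to the finite automorphism group of $P$.

Adding earlier columns to the last column of $\gamma$ moves $b$ through its class in $\mathbb Z^{n-1}/A\mathbb Z^{n-1}$. It thus suffices to count the classes $b$ that occur. They all satisfy $b^tA^{-1}b\equiv-\Delta/h\pmod1$.

Fix one such class $b_0$, coming from $S_0$. The identity $S_0\operatorname{adj}(S_0)=\Delta I$ shows that $\Delta\mathbb Z^{n-1}\subset A\mathbb Z^{n-1}+\mathbb Zb_0$. Hence $\Delta b\equiv tb_0$ for some $t$ modulo $h$. Evaluating $x^tA^{-1}x$ modulo $1$ on both sides gives $\Delta(t^2-\Delta^2)\equiv0\pmod h$. This has $\ll h^\varepsilon$ solutions $t$, and each gives at most $\Delta^{n-1}$ classes $b$. ∎

**Lemma 7.** *Let $q\in\mathbb N$ and $K\ge1$. Call $\gamma,\gamma'\in\mathcal A_\lambda$ close if every entry $2(A(\gamma)-A(\gamma'))_{ij}$ is divisible by $q$ and is $\ll X^2\lambda_i\lambda_j/K$. The number of close pairs is*
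$$\ll\omega(\lambda)^{-1}X^{d+\varepsilon}\big(1+X^2/(qK)\big)^k .$$

*Proof.* We may assume $\mathcal A_\lambda\ne\emptyset$. Then $X^{-1}\ll\lambda_j\ll X^{n-1}$ and $\delta(\gamma)\ge X^{-O(1)}$.

Let $r(A)$ count the $\gamma\in\mathcal A_\lambda$ with $A(\gamma)=A$. Since $H_{n-1}(\gamma)^2\asymp\det A(\gamma)$, Lemmas 6 and 4 give
$$\sum_Ar(A)^2\ll X^\varepsilon\sum_{\gamma\in\mathcal A_\lambda}\frac{\lambda_n^n}{\delta(\gamma)}\ll\lambda_n^nX^{d+2\varepsilon}.$$
The number of integer symmetric matrices close to a given $A$ is
$$\ll\big(1+X^2/(qK)\big)^k\prod_{i\le j<n}\max(1,\lambda_i\lambda_j).$$
We have $2r(A)r(A')\le r(A)^2+r(A')^2$ and $\omega(\lambda)\lambda_n^n=\prod_{i<j<n}\lambda_i/\lambda_j$. With $u_j=\log\lambda_j$, it therefore remains to prove
$$\sum_{i\le j<n}\max(0,u_i+u_j)\le\sum_{i<j<n}|u_i-u_j| .$$

Here $\sum_{j<n}u_j\le0$. Adding a nonnegative constant to all the $u_j$, we may assume this sum is zero. Put $s=\frac12\sum_{j<n}|u_j|$, which we may assume positive. By (1.1), the right side is at least $(n-1)s$. The left side equals
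$$ns-\sum_{u_i>0>u_j}\min(|u_i|,|u_j|)\ \le\ ns-\sum_{u_i>0>u_j}\frac{|u_i||u_j|}{s}=(n-1)s .\qquad∎$$

**Proposition 8.** *Let $\alpha=a/q+\beta$ with $(a,q)=1$, and put $K=1+T^2|\beta|$. If $qK\ll T$, then*
$$\Theta(\tau)\ll T^{d+\varepsilon}(qK)^{-5/2}.$$

*Proof.* At first we do not assume $qK\ll T$. Take $X=Y=T^{1/2}$ and $\Phi=e(\alpha F)$. We have
$$F(\gamma_1\gamma_2)=\operatorname{tr}\big((\gamma_1^tP\gamma_1)(\gamma_2Q\gamma_2^t)\big)=x\cdot y,$$
where $x,y\in\mathbb Z^D$ list the entries with $i\le j$ of the two symmetric matrices, the off-diagonal entries of $y$ being doubled.

We use the double large sieve argument of [BI]. Write
$$x_{ij}=\frac{T\lambda_i\lambda_j}K(u_{ij}+\theta_{ij}),\qquad y_{ij}=\frac T{K\lambda_i\lambda_j}(u'_{ij}+\theta'_{ij}),$$
with integers $u_{ij},u'_{ij}\ll K$ and $\theta_{ij},\theta'_{ij}\in[0,1)$. Put $\xi=\beta T^2/K^2$, so that $|\xi|\le1/K$. Then $\beta\,x\cdot y$ differs from $\xi\,u\cdot u'$ by a negligible phase.

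Group the $\gamma_1$ by $(x\bmod q,u)$ and the $\gamma_2$ by $(y\bmod q,u')$. The resulting kernel $e(a\,x\cdot y/q)\,e(\xi\,u\cdot u')$ is a tensor product of $2D$ matrices:

- $D$ finite Fourier matrices, each of operator norm $q^{1/2}$;
- $D$ matrices $(e(\xi jj'))_{|j|,|j'|\ll K}$, each of operator norm $\ll K^{1/2}$. This is trivial for $K\le2$. Otherwise $|\xi|\asymp1/K$, and it follows from the large sieve.

Two elements in the same group are close. So Lemma 7, applied to $\mathcal A_\lambda$ and by symmetry to $\mathcal B_\lambda$, bounds the squared $\ell^2$ norms of the two grouped coefficient vectors. We get
$$\omega(\lambda)\mathcal M_\lambda(\Phi)\ll(qK)^{D/2}\,T^{k+\varepsilon}\big(1+T/(qK)\big)^k .$$
Only $O(T^\varepsilon)$ of the sets $\mathcal A_\lambda$ are nonempty. Lemma 5 now yields
$$\sum_\gamma\varphi(\gamma/T)e(\alpha F(\gamma))\ll\|\varphi\|_{C^r}\Big(T^{d-n/2}+(qK)^{D/2}T^{k+\varepsilon}\big(1+T/(qK)\big)^k\Big).$$

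Write $e^{-F(g)}=\sum_{j\ge0}\varphi_j(g/2^j)$, where the $\varphi_j$ are supported in a fixed ball and their $C^r$ norms decay faster than any power of $2^{-j}$. Replacing $T$ by $2^jT$ changes the bracket by a factor $2^{O(j)}$. So the bracket also bounds $\Theta(\tau)$.

For $qK\ll T$ this gives
$$\Theta(\tau)\ll T^{d-n/2}+T^{d+\varepsilon}(qK)^{-n(n-3)/4},$$
which suffices because $n\ge5$. ∎

## 4. Frequencies near zero

**Proposition 9.** *If $K=1+T^2|\alpha|\ll T$, then*
$$\Theta(\tau)=c\,k!\,\tau^{-k}+O\big(T^{d-5/2+\varepsilon}K^{1/2}\big).$$

We use three standard facts, collected in [BL, Section 2]. Below, $\varpi$ runs over the spherical automorphic spectrum of $\Gamma$. Its parameter $\mu\in\mathbb C^n$ has sum zero, and is purely imaginary in the tempered case.

1. **Pre-trace formula.** For smooth, compactly supported, bi-$\mathrm{SO}(n)$-invariant $f$ with spherical transform $\tilde f$,
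$$\sum_\gamma f(z^{-1}\gamma w)=\int\tilde f(\mu_\varpi)\varpi(z)\overline{\varpi(w)}\,d\varpi .$$
2. **Local Weyl bound** [BL, Lemma 1]. For $t\in\mathbb R^n$ with sum zero,
$$\int_{|\operatorname{Im}\mu_\varpi-t|\le1}|\varpi(z)|^2d\varpi\ll_z\prod_{i<j}(1+|t_i-t_j|).$$
3. **Shape of the parameters** (Mœglin–Waldspurger and Jacquet–Shalika). Each $\mu_\varpi$ is a union of strings $(s+\frac{l-1}2,s+\frac{l-3}2,\dots,s-\frac{l-1}2)$ with $|\operatorname{Re}s|\le\frac12$. The multiset of pairs $(s,l)$ is stable under $s\mapsto-\bar s$. The length $l=n$ occurs only for the constant function.

*Proof of Proposition 9.* Write $F(\gamma)=c_0\|z^{-1}\gamma w\|^2$ with $z,w\in G$ and $c_0=(\det PQ)^{1/n}$. Put $\tau'=c_0\tau$ and $f(g)=e^{-\tau'\|g\|^2}$. The pre-trace formula extends to this rapidly decreasing $f$ by smooth truncation.

Integrating first over $N$ shows that, up to a constant,
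$$\tilde f(\mu)=\tau'^{-k/2}\int_{a_1\cdots a_n=1}e^{-\tau'\sum a_j^2}\prod_j a_j^{-\mu_j}\,d^\times a .$$
Take the Mellin transform of this integral in $\tau'>0$, substituting $y_j=\sqrt{\tau'}a_j$. Mellin inversion and analytic continuation to $\operatorname{Re}\tau'>0$ give
$$\tilde f(\mu)=\text{const}\cdot\int_{\operatorname{Re}s=\sigma}\tau'^{-k/2-ns/2}\prod_j\Gamma\Big(\frac{s-\mu_j}2\Big)ds,\qquad\sigma>\max_j\operatorname{Re}\mu_j .$$

Put $s=\sigma+it$ and $u_j=t-\operatorname{Im}\mu_j$, so that $\sum u_j=nt$. We have $|\tau|\asymp K/T^2$ and $\pi/2-|\arg\tau|\gg1/K$. By Stirling's formula, on any line at a fixed distance from the poles the integral is
$$\ll\Big(\frac{T^2}K\Big)^{k/2+n\sigma/2}\int_{\mathbb R}\prod_j(1+|u_j|)^{(\sigma-1)/2}e^{-c_1|u_j|/K}\,dt\tag{4.1}$$
for some $c_1>0$. The factors $(1+|u_j|)^{-\operatorname{Re}\mu_j/2}$ have cancelled by the symmetry in Fact 3.

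For the constant function, $\mu=(\frac{n-1}2,\dots,\frac{1-n}2)$. Move the line to $\sigma=(n-2)/2$. The only pole crossed, at $s=(n-1)/2$, contributes a constant times $\tau^{-k}$. By (4.1) the remainder is $O(T^{d-n/2})$.

For every other $\varpi$ there is $b\in\{1,\dots,n-1\}$ such that $\max\operatorname{Re}\mu_j\le(b-1)/2$ and at least $b$ of the numbers $\operatorname{Im}\mu_j$ coincide. To see this, take a string attaining the maximum. If its centre is purely imaginary, let $b=l$. Otherwise it has a partner with the same imaginary part, so $2l\le n$ and $b=l+1$ works.

Fix $b$ and take $\sigma=(b-1)/2+\varepsilon$. Use Cauchy–Schwarz and Fact 2 to sum (4.1) over these $\varpi$. Up to permutations, this gives an integral over the space $\{u\in\mathbb R^n:u_1=\dots=u_b\}$, with an extra weight $\ll(1+|u|)^{k-b(b-1)/2}$. Both $b(\sigma-1)/2$ and $(\sigma-1)/2$ exceed $-1$. The contribution is therefore
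$$\ll\Big(\frac{T^2}K\Big)^{k/2+n\sigma/2}K^{\frac{n(\sigma-1)}2+(n-b+1)+k-\frac{b(b-1)}2}=T^{d-\frac{n(n-b)}2+n\varepsilon}K^{\frac D2+1-\frac{b(b+1)}2}.$$

Ignore the factor $T^{n\varepsilon}$. At $K=1$ this bound is at most $T^{d-5/2}$. At $K=T$ its exponent is
$$d+1-\frac{n(n-1)}4+\frac{b(n-1-b)}2\le d+1-\frac{n^2-1}8\le d-2 .$$
Interpolating gives the stated error term. The constant in the main term is identified by taking $\alpha=0$ and comparing with the leading asymptotic of [DRS]. ∎

## 5. Proofs of Theorem 1 and Corollary 2

Let $\Gamma_q$ be the principal congruence subgroup of level $q$. By [GN, Theorem 4.1 and Remark 4.6], there is $0<\eta_0\le1$ such that, uniformly in $q$, $\gamma_0\in\Gamma$ and $t\ge0$,
$$\#\{\gamma\in\gamma_0\Gamma_q:F(\gamma)\le t\}=\frac{\operatorname{vol}\{g\in G:F(g)\le t\}}{[\Gamma:\Gamma_q]}+O\big((1+t)^{k-\eta_0}\big).$$

Let $\mathcal G(a/q)$ be the average of $e(aF(\gamma)/q)$ over $\mathrm{SL}_n(\mathbb Z/q)$. Let $m=T^2$ be an integer, and write $\alpha=a/q+\beta$ and $\tau_\beta=1/m-2\pi i\beta$. Partial summation and Proposition 9 give, for $K=1+m|\beta|\ll T$,
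$$\Theta(\tau)=c\,k!\,\mathcal G(a/q)\,\tau_\beta^{-k}+O\big(q^{n^2}Km^{k-\eta_0}\big).\tag{5.1}$$
Take $\beta=0$, let $m$ be a large fixed power of $q$, and compare with Proposition 8. This shows that
$$\mathcal G(a/q)\ll q^{-5/2+\varepsilon}\qquad\text{for }(a,q)=1.\tag{5.2}$$
Since $\sum_{0<a<q}|1-e(a/q)|^{-1}\ll q\log q$, the series
$$\mathfrak B(m)=\frac12+\sum_{0\ne\theta\in\mathbb Q/\mathbb Z}\frac{\mathcal G(\theta)e(-m\theta)}{1-e(\theta)},\qquad\mathfrak S(m)=\sum_{\theta\in\mathbb Q/\mathbb Z}\mathcal G(\theta)e(-m\theta)\tag{5.3}$$
converge absolutely and uniformly. Denominators above $Z$ contribute $O(Z^{-1/2+\varepsilon})$.

*Proof of Theorem 1.* By orthogonality,
$$\mathcal N(m):=\#\{\gamma:F(\gamma)\le m\}=\int_{\mathbb R/\mathbb Z}\frac{\Theta(\tau)e^{m\tau}}{1-e^{-\tau}}\,d\alpha .$$
We will use $\int_{\mathbb R}\tau_\beta^{-j}e^{m\tau_\beta}d\beta=m^{j-1}/(j-1)!$ for $j\geq2$. Put $Z=m^{\eta_1}$ with $\eta_1>0$ small, and split the circle into three parts.

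*The central arc $|\alpha|\le1/T$.* Propositions 8 and 9 give
$$\Theta(\tau)-c\,k!\,\tau^{-k}\ll T^{d+\varepsilon}\min\big(T^{-5/2}K^{1/2},K^{-5/2}\big)\le T^{d-25/12+\varepsilon}.$$
Also $(1-e^{-\tau})^{-1}=\tau^{-1}+\frac12+O(|\tau|)$ and $\int d\alpha/|\tau|\ll\log T$. So this arc contributes
$$cm^k+\tfrac12ck\,m^{k-1}+O(m^{k-25/24+\varepsilon}).$$

*The major arcs $|\alpha-a/q|\le Z/m$, with $(a,q)=1$ and $2\le q\le Z$.* Apply (5.1), together with $(1-e^{-\tau})^{-1}=(1-e(a/q))^{-1}+O(Z^3/m)$. Complete the $\beta$-integrals and the series using (5.2). The contribution is
$$ck\big(\mathfrak B(m)-\tfrac12\big)m^{k-1}+O\big(m^{k-1}(Z^{n^2+5}m^{-\eta_0}+Z^{-1/2+\varepsilon})\big).$$

*The remaining $\alpha$.* By Dirichlet's theorem, $\alpha=a/q+\beta$ with $q\le T$ and $|\beta|\le1/(qT)$. Then $qK\le2T$ and $q\ge2$, and $|1-e^{-\tau}|\gg|1-e(a/q)|$. Moreover $q>Z$ or $K>Z$. By Proposition 8, the contribution is
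$$\ll m^{k-1+\varepsilon}\Big(\sum_{q>Z}q^{-3/2}+\int_Z^\infty K^{-5/2}dK\Big)\ll m^{k-1+\varepsilon}Z^{-1/2}.$$

Altogether, for some $\eta>0$,
$$\mathcal N(m)=cm^k+ck\,\mathfrak B(m)m^{k-1}+O(m^{k-1-\eta}).$$
For real $T$, put $m=\lfloor T^2\rfloor$ and expand $m^k$. ∎

*Proof of Corollary 2.* Take $P=Q=I$. By (5.3), $1+\mathfrak B(m)-\mathfrak B(m-1)=\mathfrak S(m)$. The asymptotic formula follows by computing $\mathcal N(m)-\mathcal N(m-1)$.

By the Chinese remainder theorem, $\mathfrak S=\prod_\ell\sigma_\ell$ over primes $\ell$, where $\sigma_\ell$ is the part of the series with $\ell$-power denominators. By (5.2), $\sigma_\ell=1+O(\ell^{-5/4})$. Also $\sigma_\ell$ is a continuous function on $\mathbb Z_\ell$, and is the density of the image under $F$ of Haar measure on $\mathrm{SL}_n(\mathbb Z_\ell)$.

Every element of $\mathbb Z_\ell$ is a sum of four squares. Hence every $m\in\mathbb Z_\ell$ equals $F(\gamma)$ for an upper unitriangular $\gamma$ with $\gamma_{12}=1$. At this point $\partial F/\partial\gamma_{12}=2\ne0$, so $F$ is a submersion and $\sigma_\ell(m)>0$. By compactness, $\mathfrak S\asymp1$.

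Finally, $\mathfrak S$ is a uniform limit of periodic functions. By the prime number theorem in progressions it has a mean value over the primes, and this mean is positive. Summing over primes $m\le T^2$ proves the last assertion. ∎

## 6. Proof of Theorem 3

Now let $F=\sum L_l^p$, with $n$ sufficiently large in terms of $p$. Fix a smooth compactly supported $\chi:\mathbb R\to[0,1]$ equal to $1$ on $[0,1]$. Put
$$S(\alpha)=\sum_{\gamma\in\Gamma}\chi\big(F(\gamma)/T^p\big)e(\alpha F(\gamma)),\qquad h=\Big\lfloor\frac n{4p}\Big\rfloor,\qquad\kappa=\frac{n^2}{14(64p)^p}.$$
We may assume $\kappa\ge2n\geq 12p$.

We show that frequencies at which $S$ is large repel each other. This strategy comes from Bentkus and Götze [BG]; see also [RM].

### 6.1. Cut norms

Let $\Psi(x_1,\dots,x_s)$ be a real multilinear form in $s\geq2$ vector variables. Let $I$ be an axis-parallel box, either of real points or of integer points. Define
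$$\|\Psi\|_I=\sup\Big|\mathbb E_{x\in I}\,e(\Psi(x))\prod_{i=1}^sb_i(x)\Big|,$$
where $|b_i|\le1$ and $b_i$ does not depend on $x_i$.

Any term in the phase that omits a variable can be absorbed into the $b_i$. So can the indicator of a box. In particular, the cut norm is unchanged by translating $I$. It has three further properties.

**(C1)** If each side of $I'$ is $\ll$ the corresponding side of $I$, then $\|\Psi\|_I\ll\|\Psi\|_{I'}$. To prove this, cover $I$ by disjoint translates of $I'$.

**(C2)** We have $\|\Psi_1\|_I\|\Psi_2\|_I\ll\|\Psi_1\pm\Psi_2\|_I$. To prove this, multiply the two averages, over $x$ and $y$, and substitute $y=x+v$ with $v\in I-I$. For fixed $v$, each term of $\Psi_2(x+v)-\Psi_2(x)$ omits a variable. This is the argument for subadditivity of analytic rank in [L].

**(C3)** We have $\|\Psi\|_I^{2^s}\le\mathbb E_{x,x'\in I}\,e(\Psi(x-x'))$. This follows from applying Cauchy–Schwarz once in each variable.

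We use the form in $s=2p$ variables
$$\Psi(U_1,\dots,U_p,B_1,\dots,B_p)=p!\sum_l\prod_{i=1}^pL_l(U_iB_i),\qquad U_i\in M_{n\times h},\quad B_i\in M_{h\times n}.$$
For an integer $2\le R\le T^{1/4}$, let $I_R$ be an integer box in which each entry of each $U_i$ takes $\lfloor T/R^3\rfloor$ values, and each entry of each $B_i$ takes $R$ values.

**Lemma 10.** *If $R^{2p+1}T^{-p}\le|\alpha|\le R^{1-2p}$, then $\|\alpha\Psi\|_{I_R}\ll R^{-7\kappa}$.*

*Proof.* We first show that on the real unit cube,
$$\|\xi\Psi\|\ll|\xi|^{-7\kappa}.\tag{6.1}$$
Define $\Psi'$ like $\Psi$, with $h'=16ph\ge2n$ in place of $h$. Splitting each $U_i$ and $B_i$ into $16p$ blocks writes $\Psi'$ as a sum of $(16p)^p$ copies of $\Psi$. By (C2) and (C3),
$$\|\xi\Psi\|^{(64p)^p}\ll\mathbb E\,e\Big(p!\,\xi\sum_ly_l^{(1)}\cdots y_l^{(p)}\Big).$$
Here the $y^{(i)}$ are independent copies of $(L_l(UB))_l$, where $U\in M_{n\times h'}$ and $B\in M_{h'\times n}$ have independent entries with the triangular distribution on $[-1,1]$.

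This random vector has a bounded, compactly supported density $f$. To see boundedness, dominate the law of $(U,B)$ by a multiple of a standard Gaussian. For Gaussian $U$ and fixed $B$, the density of $UB$ is $\ll\det(B^tB)^{-n/2}$. For Gaussian $B$ this has finite expectation, because $\det(B^tB)$ is a product of independent chi-squared variables, each with at least $h'-n+1>n$ degrees of freedom.

Fix $y^{(3)},\dots,y^{(p)}$. By Cauchy–Schwarz and Plancherel, the expectation over $y^{(1)},y^{(2)}$ is
$$\ll\|f\|_2^2\,|\xi|^{-n^2/2}\prod_{i\ge3}\prod_l|y_l^{(i)}|^{-1/2}.$$
The last product has finite expectation. This proves (6.1).

Now choose an integer $V$ with $R\le V\le T/R^3$ and $|\alpha|V^pR^p\asymp R$. The hypothesis on $\alpha$ makes this possible. By (C1), we may shrink the sides for the $U_i$ to $V$.

Write the integer variables as $\lfloor x\rfloor$, with $x$ in the real box with sides $[0,V)$ and $[0,R)$. The phase $\alpha(\Psi(\lfloor x\rfloor)-\Psi(x))$ is negligible, since each of its terms is $\ll|\alpha|V^pR^{p-1}\ll1$. Rescale to the unit cube and apply (6.1) with $|\xi|\asymp R$. ∎

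**Lemma 11.** *For all real $\alpha$ and integers $2\le R\le T^{1/4}$,*
$$S(\alpha)\ll T^d\big(T^{-n/2}+R^{-\kappa}+R^{2\kappa}\|\alpha\Psi\|_{I_R}\big).$$

*Proof.* Apply Lemma 5 with $Y=R^2$, $X=T/R^2$ and $\Phi=e(\alpha F)$. Since $\mathcal M_\lambda\ll T^d$ and $\sum\omega(\lambda)^{1/2}<\infty$, the $\lambda$ with $\omega(\lambda)<R^{-2\kappa}$ contribute $O(T^dR^{-\kappa})$.

Fix any other $\lambda$. By (1.1),
$$\sum_j|\log\lambda_j|\le\frac{4\kappa}n\log R\le\frac n2\log R .$$
So there are at least $n/2-1\ge ph$ indices $j<n$ with $R^{-1}\le\lambda_j\le R$. Choose $p$ disjoint sets of $h$ such indices. Let $U_i$ be the corresponding blocks of columns of $\gamma_1$, and $B_i$ the corresponding blocks of rows of $\gamma_2$.

By Lemma 4(a), the $\gamma_1$ with $\delta(\gamma_1)<R^{-\kappa}$ contribute $O(T^dR^{-\kappa})$ to $\mathcal M_\lambda$. By Lemma 4(b), the remaining $\gamma_1$ split into $O(\lambda_n^nR^\kappa)$ classes, in each of which the last column is a function of the other columns.

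Fix a class, and extend the coefficients $f_1,f_2$ by zero. The first $n-1$ columns of $\gamma_1$ then run over a full integer box with $O(X^d\lambda_n^{-n})$ points. The matrix $\gamma_2$ runs over a full integer box with $O(Y^{n^2})$ points. Here we may assume that all sides are $\gg1$, since otherwise $\mathcal A_\lambda$ or $\mathcal B_\lambda$ is empty.

Fix all these entries except those of the $U_i$ and $B_i$. Then
$$\gamma_1\gamma_2=U_1B_1+\dots+U_pB_p+W,$$
where $W$ may depend on the $U_i$ but does not depend on the $B_i$. Since $F$ has degree $p$, the value $F(\gamma_1\gamma_2)$ equals $\Psi$ plus terms that each omit some $B_i$. Also $f_1$ omits $B_1$, and $f_2$ omits $U_1$.

The sides for the $U_i$ are $\gg T/R^3$, and those for the $B_i$ are $\gg R$. So by (C1), the average over these variables is $\ll\|\alpha\Psi\|_{I_R}$. All the classes together contribute
$$\ll\lambda_n^nR^\kappa\cdot X^d\lambda_n^{-n}\cdot Y^{n^2}\|\alpha\Psi\|_{I_R}=T^dR^{\kappa+2n}\|\alpha\Psi\|_{I_R}.$$
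Use $2n\le\kappa$ and sum over $\lambda$ with the weights $\omega(\lambda)$. ∎

### 6.2. Large frequencies

Let $R_1\asymp T^{(p+1)/\kappa}$ be a power of $2$, and put $\alpha_0=R_1^{2p+1}T^{-p}$. We claim that
$$\int_{\alpha_0\le|\alpha|\le1}|S(\alpha)|\frac{d\alpha}{|\alpha|}\ll T^{d-p}.\tag{6.2}$$

Let $R$ be a power of $2$ between a large constant $R_0$ and $R_1$. Put
$$\mathcal E_R=\{\alpha:\|\alpha\Psi\|_{I_R}\ge R^{-3\kappa}\}.$$
For $\alpha,\alpha'\in\mathcal E_R$, property (C2) gives $\|(\alpha-\alpha')\Psi\|_{I_R}\gg R^{-6\kappa}$. By Lemma 10,
$$|\alpha-\alpha'|\notin[R^{2p+1}T^{-p},R^{1-2p}].$$
So every interval of length $R^{1-2p}$ meets $\mathcal E_R$ in measure at most $R^{2p+1}T^{-p}$. Since $0\in\mathcal E_R$, every $\alpha\in\mathcal E_R$ with $|\alpha|\ge\alpha_0$ has $|\alpha|>R^{1-2p}$. Hence
$$\int_{\alpha\in\mathcal E_R,\ \alpha_0\le|\alpha|\le1}\frac{d\alpha}{|\alpha|}\ll R^{6p-1}T^{-p}.$$

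If $\alpha$ lies in no $\mathcal E_R$, Lemma 11 with $R=R_1$ gives $S(\alpha)\ll T^{d-p-1}$. Otherwise let $R$ be least with $\alpha\in\mathcal E_R$. Then $S(\alpha)\ll T^dR^{-\kappa}$, by Lemma 11 with $R/2$, or trivially if $R$ is the first value. Since $\kappa\ge6p$, summing over $R$ proves (6.2).

### 6.3. Small frequencies

**Lemma 12.** *There is $c_F>0$ such that, with $K=1+T^p|\alpha|$,*
$$S(\alpha)=J(\alpha)+O\big(T^{d-n/3}K^{2n^2}\big),\qquad J(\alpha)=c_F\int_0^\infty\chi(t/T^p)e(\alpha t)\,d(t^{d/p}).$$

*Proof.* Put $\varphi=\chi(F)e(\alpha T^pF)$ and $f(g)=\varphi(g/T)$.

The representation $\pi_0$ of $G$ on $L^2_0(G/\Gamma)$ is $L^{2(n-1)+}$ (see [DRS] and [GN, Example 4.3]). So [GN, Theorem 4.5] gives $\|\pi_0(\beta)\|\ll_q\|\beta\|_q^{1/n'}$ for probability densities $\beta$ and $1\le q<2$, where $n'\in\{n-1,n\}$ is even. Take $q$ close to $2$. It follows that $\|\pi_0(f')\|\ll T^{d-n/3}\|f'\|_\infty$ for every $f'$ supported in $\|g\|\ll T$.

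The operator $\pi_0(f)$, extended by zero on constants, has kernel $\sum_\gamma f(x\gamma y^{-1})-\int f$. Derivatives of this kernel in $x$ and $y$ correspond to right- and left-invariant derivatives of $f$. Those of total order at most $2n^2$ are $O(K^{2n^2})$.

Apply the local Sobolev inequality of order $n^2$ at $x=I$. By duality, it bounds the $L^2$ norms in $y$ of the kernel and of its $y$-derivatives. A second application, at $y=I$, gives
$$\sum_\gamma f(\gamma)=\int_Gf+O\big(T^{d-n/3}K^{2n^2}\big).$$

Let $M$ denote the first $n-1$ columns of a matrix, and let $u=u(M)$ be their cross product. Haar measure is proportional to $\delta(\det g-1)\,dg$. Hence
$$\int_Gf=\text{const}\cdot T^d\int\int_{v\in u^\perp}\varphi\big(M,\,v+T^{-n}u/|u|^2\big)\,dv\,\frac{dM}{|u|}.$$
The length $|u|$ is a product of distances from successive columns to subspaces of codimension at least $2$. So $|u|^{-3/2}$ is locally integrable. Deleting the shift $T^{-n}u/|u|^2$ changes $\varphi$ by $\ll\min(1,KT^{-n}/|u|)\le(KT^{-n}/|u|)^{1/2}$. It therefore changes $\int_Gf$ by $O(T^{d-n/2}K^{1/2})$.

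The remaining measure $dv\,dM/|u|$ is nonzero, locally finite and homogeneous of degree $d$. Its image under $F$ is thus a positive multiple of $d(t^{d/p})$. ∎

### 6.4. Conclusion

For $|\alpha|\le\alpha_0$ we have $K^{2n^2}\ll T^{C_p}$, where $C_p=28(64p)^p(2p+1)(p+1)$. This exponent does not depend on $n$. Taking $n\ge3(C_p+p+1)$, Lemma 12 gives $S-J\ll T^{d-p-1}$ in this range.

Integration by parts gives $J(\alpha)\ll T^dK^{1-\lfloor d/p\rfloor}$. Hence $\int_{|\alpha|\ge\alpha_0}|J|\,d\alpha/|\alpha|\ll T^dR_1^{-\kappa}\ll T^{d-p-1}$. Together with (6.2), we obtain
$$\int_{-1}^1|S(\alpha)-J(\alpha)|\min(T^p,|\alpha|^{-1})\,d\alpha\ll T^{d-p}.\tag{6.3}$$

Let $\phi^-\le\mathbf 1_{[0,T^p]}\le\phi^+$ be Selberg's minorant and majorant [M, Chapter 1]. They are at $L^1$ distance $1$ from the indicator, and their Fourier transforms are supported in $[-1,1]$. These transforms are therefore $\ll\min(T^p,|\alpha|^{-1})$. By Fourier inversion and (6.3),
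$$\sum_\gamma\chi\Big(\frac{F(\gamma)}{T^p}\Big)\phi^\pm(F(\gamma))=c_F\int_0^\infty\chi\Big(\frac t{T^p}\Big)\phi^\pm(t)\,d(t^{d/p})+O(T^{d-p})=c_FT^d+O(T^{d-p}).$$
The number of $\gamma$ with $F(\gamma)\le T^p$ lies between these two sums. This proves Theorem 3. ∎
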